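\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ga}{\mathcal{G}}
\newcommand{\Ma}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\F}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Ground states for gravitational Vlasov-Poisson]{Ground states for scattering in the gravitational Vlasov-Poisson system}
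\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three dimensional gravitational Vlasov-Poisson system has a smallest solution which does not scatter, for any size in a broad class and without symmetry assumptions. This answers a question of Flynn, Ouyang, Pausader and Widmayer. The ground state is not stationary. It is strictly smaller than every nonzero stationary solution and it disperses completely in time average, although its force field is not $o(t^{-5/3})$.

The result follows from a trichotomy for large data, in which modified scattering and the formation of bound structures are both open conditions. We also show that every compactly supported, spherically symmetric Lipschitz steady state can form out of pure radiation, so that the scattering map does not extend to all large data.
\end{abstract}

\maketitle

\section{Introduction}

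A self-gravitating collisionless gas is described by a density $f(t,x,v)\ge0$ on $\R\times\R^3\times\R^3$ solving
\begin{equation}\label{VP}
(\partial_t+v\cdot\nabla_x)f+E\cdot\nabla_vf=0,\qquad E=K*\rho,\qquad \rho=\int f\,dv,\qquad K(x)=-\frac{x}{4\pi|x|^3}.
\end{equation}
Solutions with sufficiently decaying data are global \cite{LP,Pf,Sch}. Small solutions disperse \cite{BD} and undergo modified scattering \cite{CK,IPWW}. Wave operators and a scattering map near vacuum were constructed by Flynn, Ouyang, Pausader and Widmayer \cite{FOPW}; see also \cite{Big}. On the other hand, \eqref{VP} has many stationary solutions, a large class of which is orbitally stable \cite{GR,LMR}. Virial and pseudo-conformal identities give partial information on general solutions \cite{DSS}.

In \cite{FOPW} it is asked whether \eqref{VP} has a ground state, in the sense of a smallest solution which fails to scatter, and whether a solution can scatter towards a nonzero stationary solution. We answer both questions, and we show that the solutions involved are of different kinds.

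Write $z=(x,v)$, and let $\X$ be the set of Lipschitz functions $f_0\ge0$ on $\R^6$ with
\[
\norm{f_0}_\X:=\norm{\ip{z}^{14}f_0}_{L^\infty}+\norm{\ip{z}^{14}\nabla f_0}_{L^\infty}<\infty .
\]
The ball $\X_A=\{\norm{f_0}_\X\le A\}$ is compact for uniform convergence, and we always give it this topology. A subset of $\X$ is \emph{open} if it meets each $\X_A$ in an open set.

We say that a solution \emph{scatters} if it behaves like the small solutions of \cite{FOPW}. That is, $\norm{E(t)}_{L^\infty}\lesssim t^{-2}$ and, locally uniformly and in $L^1$,
\begin{equation}\label{modscat}
f(t,x+tv-\ln(t)E_\infty(v),v)\to f_\infty(x,v)\quad\text{as }t\to+\infty,\qquad E_\infty=K*\int f_\infty\,dx .
\end{equation}
The potential energy (with its sign reversed) and the \emph{binding energy} are
\begin{equation}\label{defbeta}
W(t):=\frac12\norm{E(t)}_{L^2}^2,\qquad \beta(f_0):=\lim_{T\to\infty}\frac1{2T}\int_0^TW(t)\,dt .
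\end{equation}
We distinguish scattering, galaxy-forming and marginal data:
\[
\Sc:=\{f_0\in\X:\ f\text{ scatters}\},\qquad \Ga:=\{f_0\in\X:\ \beta(f_0)>0\},\qquad \Ma:=\X\setminus(\Sc\cup\Ga).
\]
Finally, a \emph{size} is a map $\N:\X\to[0,\infty]$ which is positively homogeneous of degree one, lower semicontinuous on each $\X_A$, finite at some $f_0\neq0$, and such that $\norm{\cdot}_\X\lesssim\N$.

\begin{theorem}\label{main}
Let $(X,V)(t,z)$ denote the characteristics of \eqref{VP}.
\begin{enumerate}[label=(\roman*)]
\item (Two stable regimes) The limit \eqref{defbeta} exists for all $f_0\in\X$, and $\beta$ is lower semicontinuous on each $\X_A$. The sets $\Sc$ and $\Ga$ are disjoint and open.

\item (Marginal solutions) Every nonzero $f_0\in\X$ has a positive multiple in $\Ma$. A solution with data in $\Ma$ disperses in time average,
\begin{equation}\label{evap}
\int_1^T\Big(\norm{E(t)}_{L^2}^2+\norm{\rho(t)}_{L^{5/3}}^{5/3}\Big)dt\lesssim T^{1/3}\ln^2(T),\qquad T\ge2,
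\end{equation}
but it misses the scattering rates by a power of $t$:
\begin{equation}\label{slow}
\begin{gathered}
\limsup_{t\to\infty}t^{5/3}\norm{E(t)}_{L^\infty}>0,\qquad \limsup_{t\to\infty}t^2\norm{\rho(t)}_{L^\infty}\ge\frac1{162},\\
\limsup_{t\to\infty}\ t^{-1/3}\sup_{z\in\supp f_0}|X(t,z)-tV(t,z)-x|>0 .
\end{gathered}
\end{equation}

\item (Ground states) For every size $\N$, the threshold
\[
\N_*:=\inf\{\N(f_0):\ f_0\in\X\setminus\Sc\}
\]
is positive, finite and attained. Every minimizer belongs to $\Ma$. In particular $\N(f_0)>\N_*$ for all $f_0\in\Ga$. Moreover
\[
\inf\{\N(F):\ F\in\X\text{ is stationary},\ F\neq0\}>\N_* .
\]
\end{enumerate}
\end{theorem}

The second result shows that a single solution can have different types in the past and in the future. Scattering as $t\to-\infty$ means that $f(-t,x,-v)$ scatters.

\begin{theorem}\label{capture}
Let $F\in\X$ be a nonzero, compactly supported, spherically symmetric stationary solution with mass $M_F$. There is a solution $f$ with compactly supported, spherically symmetric data in $\X$ which scatters as $t\to-\infty$ and satisfies
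\[
f(t)=F+h(t),\qquad t\ge0 .
\]
The radiation $h$ satisfies \eqref{modscat} for $v\ne0$, with asymptotic field $E_\infty=K*\int h_\infty\,dx+M_FK$.
\end{theorem}

\begin{remark}
Some comments are in order.
\begin{enumerate}[leftmargin=*]
\item Examples of sizes are $\norm{f_0}_\X$, the norms $\norm{\ip{z}^kf_0}_{H^s}$ with $k\ge14$ and $s>4$, and $\norm{\ip{z}^7\mu_0}_{W^{1,\infty}}^2$, where $\mu_0=\sqrt{f_0}$ is the unknown of \cite{FOPW}. One may set $\N=\infty$ outside the spherically symmetric functions, or outside those supported in a given ball. A Gevrey norm on a ball gives ground states in $C_c^\infty$. The class $\X$ is smaller than the small data class of \cite{FOPW}; in particular it imposes finite energy.

\item We have $\beta>0$ exactly when, for some $R$, the time averages of $m_R(t)=\sup_x\int_{B(x,R)}\rho(t)$ do not tend to zero. Indeed $m_R^2/R\lesssim W\lesssim m_R^{1/6}+R^{-1}$, because $\rho$ is bounded in $L^1\cap L^{5/3}$. Thus $\Ga$ contains all nonzero stationary or time-periodic solutions. Part (i) says that the presence of bound matter survives perturbation, whether or not the bound state itself is stable.

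\item The energy minimizers which are called ground states in the stability theory lie in $\Ga$. They are therefore never ground states for scattering. The closest result we know is due to Masaki \cite{Mas}: for the focusing mass-subcritical Schr\"odinger equation, a minimal non-scattering solution exists and is smaller than the ground state standing wave. Here we also determine the long time behavior of the minimal solution, to the extent of \eqref{evap}--\eqref{slow}.

\item The power in \eqref{evap} is that of parabolic expansion, $W\sim t^{-2/3}$. It is realized by Kurth's solution of zero energy \cite{Ku}, whose density $f$ is unbounded. The exponent $5/3$ appears in Pankavich \cite{Pan}, where decay $t^{-a}$ of the field with $a>5/3$ is shown to imply modified scattering for compactly supported plasmas.

\item Theorem \ref{capture} is more elementary than Theorem \ref{main} and relies on Newton's theorem. It is not an asymptotic stability statement.
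\end{enumerate}
\end{remark}

\subsubsection*{About the Proofs}
The search for a minimal non-scattering solution goes back to the concentration-compactness method, see \cite{KM}. In $\X_A$ compactness is free, and the work lies in showing that two statements about $t=\infty$ can be certified at a finite time.

For scattering, we use that in the variable $x/t$ the density at each length scale stops moving after a certain time. This bounds the present force field by the history of the solution (Lemma \ref{history}) and leads to a finite time criterion (Proposition \ref{criteria}).

For the binding energy, the virial identity relates $\beta$ to the limit of $t^{-2}\iint|x|^2f$. We show that this quantity is almost increasing, uniformly on $\X_A$ (Proposition \ref{monotone}). The virial identity alone does not give this, since the forces inside a bound cluster do not decay. We remove these forces by replacing the moment of inertia with a convex functional which treats dense clusters as points. Its maximizers only cut the distribution along planes near which there is little mass, and the attraction across such planes is integrable in time. This is a continuum analogue of Graf's function in $N$-body scattering \cite{Gr}, and the error $t^{-2/3}$ is familiar from the Newtonian $N$-body problem \cite{MS}. The functional is built from the monotone projection used for sticky particles \cite{NS}.

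A ground state is then a limit of smaller solutions, which scatter. Hence it lies on the boundary of $\Sc$ and cannot belong to the open set $\Ga$.

\subsubsection*{Open Questions}
\begin{itemize}
\item We do not settle the other large data problem raised in \cite{FOPW}, namely whether all solutions of the repulsive system scatter; see \cite{IR,Pe,Wa} for known estimates. Sections \ref{secfield} and \ref{secscat} do not use the sign of $K$, so a repulsive counterexample would also satisfy \eqref{slow}.
\item Are ground states asymptotically self-similar, with $\norm{E(t)}_{L^\infty}\approx t^{-5/3}$? We do not prove uniqueness or pointwise decay in time. Nor do we exclude that they converge in a sense weaker than our definition of scattering.
\item Does $\Ma$ have empty interior?
\end{itemize}

\subsection{Pseudo-Conformal Variables}
Let $\nu=f_0\,dz$, with total mass $M$. For $t\ge1$ we use the volume preserving variables of \cite{FOPW}, keeping $t$ as the time:
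\[
q=x/t,\qquad p=x-tv,\qquad \gamma(t,q,p)=f(t,x,v).
\]
The density and the field become
\[
\varrho(t,q)=\int\gamma\,dp=t^3\rho(t,tq),\qquad \F(t,q)=(K*\varrho)(t,q)=t^2E(t,tq),
\]
and $\gamma$ is constant along the Hamiltonian flow
\begin{equation}\label{char}
\dot q=-t^{-2}p,\qquad \dot p=-t^{-1}\F(t,q).
\end{equation}
We write $p_1$ for the value of $p$ on a characteristic at time $1$. Norms without a subscript are $L^\infty$ norms, unless stated otherwise.

\section{The Force Field}\label{secfield}

We use the standard bounds (see \cite{Re})
\begin{equation}\label{pot}
\norm{K*\rho}\lesssim\norm{\rho}_{L^1}^{1/3}\norm{\rho}^{2/3},\qquad
\norm{\nabla K*\rho}\lesssim(1+\norm{\rho}_{L^1}+\norm{\rho})\ln(2+\norm{\nabla\rho}).
\end{equation}
If $\rho$ and $\rho'$ are the images of $\nu$ under maps $Y$ and $Y'$, then cutting $K$ off smoothly at radius $\delta$ gives
\begin{equation}\label{stab}
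\norm{K*(\rho-\rho')}\lesssim\delta\,(\norm{\rho}+\norm{\rho'})+\delta^{-3}\int|Y-Y'|\,d\nu .
\end{equation}

\begin{proposition}\label{cauchy}
Each $f_0\in\X_A$ launches a unique global solution whose density $\rho$ is bounded on bounded time intervals. It conserves mass, momentum and energy, and
\[
\norm{f(t)}_\X+\norm{E(t)}_{W^{1,\infty}}\le C(A,T),\qquad |t|\le T .
\]
If $f_0^n\to f_0$ in $\X_A$, then $f^n\to f$ and $E^n\to E$ uniformly for $|t|\le T$.
\end{proposition}

\begin{proof}
We use three classical results. Data in $C^1_c$ have global classical solutions \cite{Pf,Sch}. For these, $\iint|v|^7f(t)$ is bounded on $[-T,T]$ in terms of $T$, $\norm{f_0}_{L^1\cap L^\infty}$ and $\iint|v|^7f_0$ \cite{LP,Pal}. Weak solutions with bounded $\rho$ are unique \cite{Lo}.

For $f_0\in C^1_c\cap\X_A$, the moment bound controls $\rho$ in $L^1\cap L^{10/3}$, and hence $E$ in $L^\infty$. The flow $Z=(X,V)$ therefore satisfies $\ip{Z(t,z)}\approx\ip{z}$, so the weights are propagated. It follows that $\norm{\rho}\lesssim1$ and
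\[
\norm{\nabla\rho(t)}\lesssim\norm{DZ(t)}\lesssim\exp\Big|\int_0^t(1+\norm{\nabla E})\,ds\Big| .
\]
Together with \eqref{pot} and Gr\"onwall's lemma, this gives the stated bounds. General data are reached by truncation, mollification and the Arzel\`a-Ascoli theorem. The same compactness, combined with uniqueness, gives continuous dependence.
\end{proof}

We measure the deviation from free streaming by
\[
Q(t):=1+\sup\{|p(s)-p_1|:\ 1\le s\le t,\ z\in\supp f_0\},\qquad G(t):=1+\int_1^tQ(s)^4\,\frac{ds}{s^2}.
\]
The function $Q$ is continuous and nondecreasing, and \eqref{char} gives
\begin{equation}\label{Qgrowth}
Q(t)\le Q(T)+\int_T^t\norm{\F(s)}\,\frac{ds}s,\qquad 1\le T\le t .
\end{equation}
Set $B:=M+\norm{\ip{p}^{14}\gamma(1)}$, which is bounded on $\X_A$. Since $\gamma\le B\ip{p_1}^{-14}$ and $|p_1|\ge|p|-Q$ on the support,
\begin{equation}\label{rhoQ}
\norm{\varrho(t)}\lesssim BQ(t)^3 .
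\end{equation}

\begin{lemma}\label{history}
There is an absolute constant $C$ such that, for $t\ge1$,
\begin{equation}\label{hist}
\norm{\F(t)}\le CB+18\int_1^t\big(\norm{\varrho(s)}+CB\big)Q(s)\,\frac{ds}{s^2}.
\end{equation}
In particular $\norm{\F(t)}\lesssim BG(t)$.
\end{lemma}

\begin{proof}
Fix $t$ and $q_0$, and let $m(r)$ be the mass of $\varrho(t)$ in the ball $B(q_0,r)$. Then
\begin{equation}\label{layer}
|\F(t,q_0)|\le\frac1{4\pi}\int_0^\infty\frac{dm(r)}{r^2}=\frac1{2\pi}\int_0^\infty\frac{m(r)}{r^3}\,dr .
\end{equation}
For $1\le s\le t$ let $\ell(s)=\int_s^tQ(s')(s')^{-2}ds'$. As $Q$ is nondecreasing, every characteristic in the support satisfies
\[
|q(t)-q(s)|\le\big(1+|p_1|/Q(s)\big)\,\ell(s).
\]

Let $r\ge\ell(s)$ and consider the particles which are in $B(q_0,r)$ at time $t$. Those with $|p_1|\le Q(s)$ were in $B(q_0,3r)$ at time $s$, so their mass is at most $36\pi r^3\norm{\varrho(s)}$. Those with $2^{j-1}Q(s)<|p_1|\le2^jQ(s)$, $j\ge1$, were at time $s$ in the set
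\[
|q-q_0|\le2^{j+1}r,\qquad |p|\le2^{j+1}Q(s),
\]
and carry values $\gamma\lesssim B(2^jQ(s))^{-14}$. Their mass is $\lesssim 2^{-8j}Br^3$. Summing over $j$,
\[
m(r)\le36\pi\big(\norm{\varrho(s)}+CB\big)r^3\qquad\text{for }r\ge\ell(s).
\]

In the range $r\le\ell(1)$ of \eqref{layer} we substitute $r=\ell(s)$, which produces the integral in \eqref{hist}. For $r\ge\ell(1)$ we take $s=1$ and find $m(r)\lesssim B\min\{r^3,1\}$, which contributes $CB$. The last assertion follows from \eqref{rhoQ}.
\end{proof}

\section{Modified Scattering for Large Data}\label{secscat}

We first show that optimal decay of the field implies \eqref{modscat}, adapting the small data argument of \cite{FOPW}. For use in Theorem \ref{capture} we allow an external field.

\begin{lemma}\label{sharp}
Let $\gamma(1)\in\X$, and let $\gamma$ be transported by \eqref{char} with $\F=K*\varrho+\F_{\rm ext}$. Here $\F_{\rm ext}\in C^1_b$ is a gradient field independent of time. If $\F$ is bounded on $[1,\infty)\times\R^3$, then the convergence \eqref{modscat} holds with $E_\infty=K*\int f_\infty\,dx+\F_{\rm ext}$.
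\end{lemma}

\begin{proof}
Let $L=\ln(2+t)$. All characteristics satisfy $|p-p_1|\lesssim L$, so $\norm{\varrho}\lesssim L^3$.

\emph{Derivatives.} Let $Z_t$ be the flow of \eqref{char} from time $1$, and put $a=\norm{\nabla\F}$ and $\Lambda(t)=\int_1^ta\,s^{-2}ds$. A linearized solution with $|\delta q(1)|,|\delta p(1)|\le1$ satisfies
\[
|\delta p(t)|\le1+\int_1^ta|\delta q|\,\frac{ds}s,\qquad |\delta q(t)|\le2+\int_1^ta|\delta q|\,\frac{ds}{s^2},
\]
where the second bound follows from the first by Fubini's theorem. Hence
\[
\norm{DZ_t}\lesssim e^{\Lambda}\Big(1+\int_1^ta\,\frac{ds}s\Big)\le t(1+\Lambda)e^\Lambda .
\]
The inverse of a symplectic matrix has the same norm, so $\norm{\nabla\varrho}\lesssim L^3\norm{DZ_t}$. By \eqref{pot}, $a\lesssim L^3(L+\Lambda)$. Gr\"onwall's lemma shows that $\Lambda$ is bounded, and therefore
\begin{equation}\label{deriv}
\norm{\nabla\F(t)}\lesssim L^4,\qquad \norm{\nabla_{q,p}\gamma(t)}\lesssim L^5 .
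\end{equation}

\emph{The field.} For $t\le t'\le2t$ we have $\int|q(t')-q(t)|\,d\nu\lesssim L/t$. Applying \eqref{stab} with $\delta=t^{-1/4}$ and summing dyadically, we obtain a bounded continuous field $E_\infty$ with
\begin{equation}\label{Econv}
\norm{\F(t)-E_\infty}\lesssim t^{-1/4}L^3 .
\end{equation}

\emph{The distribution.} The left side of \eqref{modscat} equals $g(t,x,v)=\gamma(t,q,p)$, where $p=x-\ln(t)E_\infty(v)$ and $q=v+p/t$. The velocity of this curve differs from the vector field \eqref{char} by
\[
\big(-t^{-2}E_\infty(v),\ t^{-1}[\F(t,q)-E_\infty(v)]\big).
\]
By \eqref{deriv} and \eqref{Econv}, this difference is $O(\ip{x}t^{-6/5})$. Since $\gamma$ is constant along characteristics, $|\partial_tg|\lesssim\ip{x}t^{-6/5}L^5$. Thus $g$ converges locally uniformly to a function $f_\infty$.

Finally, $g(t)$ is the image of $\nu$ under $\big(p(t)+\ln(t)E_\infty(V(t)),V(t)\big)$. On each characteristic, $V(t)$ and $q(t)$ tend to a common limit with error $O(L/t)$. By \eqref{char}, \eqref{deriv} and \eqref{Econv}, the first component converges as well. Hence $f_\infty$ has mass $M$, and the convergence holds in $L^1$ by Scheff\'e's lemma. Also $\varrho(t)\to\int f_\infty\,dx$ narrowly, which identifies $E_\infty$.
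\end{proof}

\begin{proposition}\label{criteria}
For each $A$ there is $c>0$ such that a solution with data in $\X_A$ scatters under any one of the following conditions:
\begin{enumerate}[label=(\alph*)]
\item $Q(T)+G(T)\le cT^{1/3}$ for some $T\ge1$;
\item $Q(t)=o(t^{1/3})$;
\item $\norm{E(t)}=o(t^{-5/3})$;
\item $\limsup_{t\to\infty}t^2\norm{\rho(t)}<1/162$.
\end{enumerate}
The set $\Sc$ is open.
\end{proposition}

\begin{proof}
Assume (a) and put $b=cT^{1/3}$. As long as $G\le2b$, Lemma \ref{history} and \eqref{Qgrowth} give $Q(t)\le b(1+C_A\ln(t/T))$ for $t\ge T$. Therefore
\[
G(t)\le b+b^4\int_T^\infty\big(1+C_A\ln(s/T)\big)^4\,\frac{ds}{s^2}\le b\,(1+C_A'c^3)\le\frac32b
\]
if $c$ is small. By continuity $G\le2b$ for all $t$. So $\F$ is bounded, and Lemma \ref{sharp} applies.

Condition (b) gives $G(t)=o(t^{1/3})$, hence (a). Condition (c) gives (b) by \eqref{Qgrowth}.

For the remaining statements, let $\widetilde Q(t)=1+\int_1^t\norm{\F(s)}s^{-1}ds$, so that $Q\le\widetilde Q$. Under (d), there is $\kappa<1/9$ with $18(\norm{\varrho(s)}+CB)\le\kappa s$ for large $s$. In the variable $\tau=\ln t$, \eqref{hist} becomes
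\[
\partial_\tau\widetilde Q\le C'+\kappa\int_0^\tau\widetilde Q\,d\tau' .
\]
Hence $\widetilde Q\lesssim t^{\sqrt\kappa}$, and (b) holds.

Let $\widetilde G$ be defined like $G$, with $\widetilde Q$ in place of $Q$. If $f_0\in\Sc\cap\X_A$, then $\widetilde Q\lesssim\ln(2+t)$ and $\widetilde G$ is bounded. So $\widetilde Q(T)+\widetilde G(T)<cT^{1/3}$ for some $T$. By Proposition \ref{cauchy}, this persists for nearby data in $\X_A$, and it implies (a).
\end{proof}

The same estimate gives a small data statement in which derivatives need not be small.

\begin{corollary}\label{small}
There is $\eps_0>0$ with the following property. If $f_0\in\X$ is supported in $\{|x|\le R,\ |v|\le U\}$ and $R^2U\norm{f_0}\le\eps_0$, then the solution scatters, and $|v|\le2U$ on its support for all $t\ge0$.
\end{corollary}

\begin{proof}
The system is invariant under the change of units
\begin{equation}\label{scaling}
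\sigma=Ut/R,\qquad y=x/R,\qquad w=v/U,\qquad \tilde f=R^2Uf,\qquad \tilde E=RU^{-2}E .
\end{equation}
So we may take $R=U=1$. On $[0,1]$, as long as $|v|\le2$ on the support, \eqref{pot} gives $\norm{E}\lesssim\eps_0$. Thus velocities change by $O(\eps_0)$ and $B\lesssim\eps_0$. For $t\ge1$, as long as $G\le3$, we have $\norm{\F}\lesssim\eps_0$ and $Q\le1+C\eps_0\ln t$, whence $G\le5/2$. Therefore $\norm{E(t)}\lesssim\eps_0\ip{t}^{-2}$ for all $t\ge0$, and both claims follow.
\end{proof}

\section{The Binding Energy}\label{secbind}

In this section $f_0\in\X_A$, and constants depend only on $A$. We may assume $M>0$. The energy $\En=\frac12\iint|v|^2f-W$ is conserved, and interpolation gives
\[
W\lesssim\norm{\rho}_{L^{5/3}}^{5/6}\lesssim\Big(\iint|v|^2f\Big)^{1/2}.
\]
Therefore, for all $t\ge0$,
\begin{equation}\label{unif}
\norm{V(t)}_{L^2(\nu)}+W(t)+\norm{\rho(t)}_{L^{5/3}}\lesssim1,\qquad\norm{X(t)}_{L^2(\nu)}\lesssim1+t .
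\end{equation}
The moment of inertia $I(t)=\frac12\int|X(t)|^2d\nu$ satisfies the virial identity $I''=2\En+W$. Hence
\begin{equation}\label{virial}
\Gamma(t):=\int_0^t(t-s)W(s)\,ds=I(t)-\En t^2+O(1+t).
\end{equation}
The main estimate of this section is the following almost monotonicity.

\begin{proposition}\label{monotone}
The limit $\beta$ in \eqref{defbeta} exists and equals $\lim_{t\to\infty}t^{-2}\Gamma(t)$. For all $T\ge2$,
\begin{equation}\label{mono}
T^{-2}\Gamma(T)\le\beta+C_AT^{-2/3}\ln^2(T).
\end{equation}
\end{proposition}

We treat one coordinate at a time, say $x_1$, and we fix a parameter $\eps\in(0,1]$.

\subsection{Sparse Planes}
We call the plane $\{x_1=a\}$ \emph{sparse} at time $t\ge1$ if
\[
\int_{|x_1-a|\le d}\rho(t,x)\,dx\le\frac{4d}{\eps t}\qquad\text{for all }d>0 .
\]
Let $\Sigma_t$ be the set of pairs $(x,x')$ for which some sparse plane has $a$ in the closed interval between $x_1$ and $x_1'$.

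\begin{lemma}\label{sparse}
For every sparse plane $\{x_1=a\}$,
\[
\iint_{x_1>a>x_1'}\frac{\rho(t,x)\rho(t,x')}{|x-x'|^2}\,dx\,dx'\lesssim\frac{\ln(2t)}{(\eps t)^2}.
\]
Moreover
\[
\iint_{\Sigma_t}\frac{\rho(t,x)\rho(t,x')}{|x-x'|}\,dx\,dx'\lesssim\frac{\ln(2t)}{\eps t}.
\]
\end{lemma}

\begin{proof}
Let $\delta=t^{-5}$. By Young's inequality and \eqref{unif}, the pairs with $|x-x'|\le\delta$ contribute to either integral at most
\[
\norm{\rho}_{L^{5/3}}^2\,\big\||x|^{-2}\mathbf 1_{|x|\le\delta}\big\|_{L^{5/4}}\lesssim\delta^{2/5}=t^{-2}.
\]
Consider next the pairs with $d/2<|x-x'|\le d$, where $d=2^j\delta$ and $j\ge1$.

In the first integral, both points lie within distance $d$ of the plane. The contribution is thus $\lesssim d^{-2}\min\{d/(\eps t),1\}^2$.

In the second integral, fix $x$. If there is an admissible $x'$, then $B(x,d)$ lies within distance $2d$ of a sparse plane, and so has mass $\lesssim\min\{d/(\eps t),1\}$. The contribution is thus $\lesssim d^{-1}\min\{d/(\eps t),1\}$.

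There are $O(\ln(2t))$ values of $j$ with $d\le t$, and the remaining terms form geometric series.
\end{proof}

\subsection{A Monotone Projection}
Here $\ip{\cdot,\cdot}$ and $\norm{\cdot}_2$ refer to $L^2(0,M)$, and $\mathcal C$ is the cone of nondecreasing functions in that space. Let $u_t\in\mathcal C$ be the nondecreasing rearrangement of $X_1(t,\cdot)/t$ with respect to $\nu$. Rearrangement is a contraction in $L^2$, so $t\mapsto u_t$ is continuous. It is bounded by \eqref{unif}. Define
\[
\theta(m)=m-\frac M2,\qquad Y_t(m)=\int_m^Mu_t,\qquad H_t(m)=\int_m^M(u_t-\eps\theta)=Y_t(m)-\frac\eps2m(M-m).
\]
Let $\overline H_t$ be the least concave majorant of $H_t$ on $[0,M]$. Since $Y_t$ is concave,
\begin{equation}\label{HY}
Y_t-\eps M^2/8\le\overline H_t\le Y_t .
\end{equation}
The function $\eta_t=-\overline H_t'$ is the $L^2$ projection of $u_t-\eps\theta$ onto $\mathcal C$ \cite[Section 3]{NS}. Equivalently, it is the maximizer in
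\begin{equation}\label{Phi}
\Phi(t):=t\max_{\omega\in\mathcal C}\Big\{\ip{\omega,u_t-\eps\theta}-\frac12\norm{\omega}_2^2\Big\}.
\end{equation}
A \emph{contact point} is a point where $H_t=\overline H_t$. The function $\eta_t$ is constant on every interval which contains no contact point.

\begin{lemma}\label{contact}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $m\in(0,M)$ is a contact point, there is a sparse plane $\{x_1=a\}$ with $tu_t<a$ on $(0,m)$ and $tu_t>a$ on $(m,M)$.
\item For almost all $m'<m''$,
\[
0\le\eta_t(m'')-\eta_t(m')\le u_t(m'')-u_t(m').
\]
If $\eta_t(m'')\ne\eta_t(m')$, some sparse plane has $tu_t(m')\le a\le tu_t(m'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $t$. Let $m$ be an interior contact point, let $c\in[\eta(m-),\eta(m+)]$, and set $a=t(c+\eps\theta(m))$. The line of slope $-c$ through $(m,H(m))$ lies above $H$. Therefore $\int_m^{m'}(u-\eps\theta-c)\ge0$ for $m'>m$. Since $u(m')$ dominates the average of $u$ over $[m,m']$,
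\[
tu(m')\ge a+\tfrac12\eps t(m'-m)\qquad\text{for }m'>m .
\]
In the same way, $tu(m')\le a-\frac12\eps t(m-m')$ for $m'<m$. This proves (i). Letting $m'\to m$, with the two extreme choices of $c$, we also find
\begin{equation}\label{pinch}
u(m-)\le\eta(m-)+\eps\theta(m)\le\eta(m+)+\eps\theta(m)\le u(m+).
\end{equation}

Now let $m'<m''$ be points of continuity of both $u$ and $\eta$. If $[m',m'']$ contains no contact point, then $\eta(m')=\eta(m'')$. Otherwise let $m_1\le m_2$ be the first and last contact points in this interval. Then $\eta(m')=\eta(m_1-)$ and $\eta(m'')=\eta(m_2+)$, so \eqref{pinch} gives
\[
\eta(m'')-\eta(m')\le u(m_2+)-u(m_1-)-\eps(m_2-m_1)\le u(m'')-u(m').
\]
The plane associated with $m_1$ has the required position.
\end{proof}

\subsection{Almost Convexity}
We need the following elementary fact.

\begin{lemma}\label{convex}
Let $\Psi$ be continuous on $[1,\infty)$ with $|\Psi(t)|\lesssim t$, and let $\kappa\ge1$. Suppose that for each $t_0>1$ there is a $C^2$ function $\varphi\le\Psi$ with
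\[
\varphi(t_0)=\Psi(t_0),\qquad \varphi''(t_0)\ge-\kappa\,t_0^{-2}\ln(2t_0).
\]
Then, for $T\ge2$,
\[
\liminf_{t\to\infty}\frac{\Psi(t)}t\ge\frac{\Psi(T)}T-C\kappa\,\frac{\ln^2(T)}T .
\]
\end{lemma}

\begin{proof}
Let $\zeta(t)=-\kappa\int_1^t\int_s^\infty r^{-2}\ln(2r)\,dr\,ds$. Then $\zeta''=\kappa t^{-2}\ln(2t)$ and $|\zeta|\lesssim\kappa\ln^2(2t)$.

We claim that $\Psi+\zeta$ is convex. If not, then for some $\delta>0$ and some affine function $l$, the function $\Psi+\zeta+\delta t^2-l$ has an interior local maximum $t_0$. So does $\varphi+\zeta+\delta t^2-l$, whose second derivative at $t_0$ is positive. This is a contradiction.

Consequently $(\Psi(t)+\zeta(t)-\Psi(1))/(t-1)$ is nondecreasing. Comparing its values at $T$ and at infinity gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{monotone}]
Fix $t_0>1$. The law of $X_1(t_0)$ has no atoms. Hence the rank
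\[
r(z)=\nu\{z':X_1(t_0,z')\le X_1(t_0,z)\}
\]
is uniformly distributed on $(0,M)$, and $X_1(t_0)=t_0u_{t_0}(r)$ almost everywhere. For $\omega\in\mathcal C$ put $\Omega=\omega\circ r$ and
\[
\varphi_\omega(t)=\int\Omega\,X_1(t)\,d\nu .
\]
By the Hardy-Littlewood rearrangement inequality, $\varphi_\omega(t)\le t\ip{\omega,u_t}$, with equality at $t_0$. The function $\varphi_\omega$ is $C^2$, because $E$ is continuous and locally bounded in time. Symmetrizing the force, with primes denoting a second particle, we get
\begin{equation}\label{second}
\varphi_\omega''(t_0)=-\frac1{8\pi}\iint\frac{(\Omega-\Omega')(X_1-X_1')}{|X-X'|^3}\,d\nu\,d\nu' .
\end{equation}

\emph{Step 1: the quadratic functional.} Take $\omega=\eta_{t_0}$. Up to a term linear in $t$, the function $\varphi_\omega$ touches $\Phi$ from below at $t_0$. By Lemma \ref{contact}(ii),
\[
0\le(\Omega-\Omega')(X_1-X_1')\le t_0^{-1}|X-X'|^2\,\mathbf 1_{\Sigma_{t_0}}(X,X').
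\]
By \eqref{second} and Lemma \ref{sparse}, we may apply Lemma \ref{convex} to $\Phi$ with $\kappa=C/\eps$. This gives
\begin{equation}\label{step1}
\liminf_{t\to\infty}\frac{\Phi(t)}t\ge\frac{\Phi(T)}T-\frac{C\ln^2(T)}{\eps T}.
\end{equation}

\emph{Step 2: the linear functionals.} Fix $m\in(0,M)$ and let $\Psi(t)=t\overline H_t(m)$. At time $t_0$ there are contact points $m_1,m_2\in[0,M]$ and $\lambda\in[0,1]$ such that
\[
m=\lambda m_1+(1-\lambda)m_2,\qquad \overline H_{t_0}(m)=\lambda H_{t_0}(m_1)+(1-\lambda)H_{t_0}(m_2).
\]
At other times the second identity holds with $\ge$. Take $\omega=\lambda\mathbf 1_{(m_1,M)}+(1-\lambda)\mathbf 1_{(m_2,M)}$. Again $\varphi_\omega$ touches $\Psi$ from below at $t_0$, up to a linear term.

An endpoint $m_i\in\{0,M\}$ contributes nothing to \eqref{second}. An interior $m_i$ contributes the attraction across a sparse plane, by Lemma \ref{contact}(i). Lemmas \ref{sparse} and \ref{convex}, now with $\kappa=C/\eps^2$, and \eqref{HY} yield
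\[
\liminf_{t\to\infty}Y_t(m)\ge Y_T(m)-C\eps-\frac{C\ln^2(T)}{\eps^2T},
\]
uniformly in $m$.

We have $\ip{\theta,u_t}=\int_0^MY_t\,dm-\frac M2Y_t(0)$. By conservation of momentum, $Y_t(0)$ is a constant plus $O(1/t)$. Since $Y_t$ is uniformly bounded, Fatou's lemma gives
\begin{equation}\label{step2}
\liminf_{t\to\infty}\ip{\theta,u_t}\ge\ip{\theta,u_T}-C\eps-\frac{C\ln^2(T)}{\eps^2T}.
\end{equation}

\emph{Step 3: conclusion.} Taking $\omega=u_t$ in \eqref{Phi} gives a lower bound for $\Phi$, and dropping the constraint $\omega\in\mathcal C$ gives an upper bound:
\[
\frac12\norm{u_t}_2^2\le\frac{\Phi(t)}t+\eps\ip{\theta,u_t}\le\frac12\norm{u_t}_2^2+C\eps^2 .
\]
We add $\eps$ times \eqref{step2} to \eqref{step1} and obtain
\[
\liminf_{t\to\infty}\frac12\norm{u_t}_2^2\ge\frac12\norm{u_T}_2^2-C\eps^2-\frac{C\ln^2(T)}{\eps T}.
\]
Choose $\eps=T^{-1/3}$, sum over the three coordinates and use \eqref{virial}. The result is
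\[
\liminf_{t\to\infty}t^{-2}\Gamma(t)\ge T^{-2}\Gamma(T)-CT^{-2/3}\ln^2(T).
\]
Letting $T\to\infty$ shows that $t^{-2}\Gamma(t)$ has a limit $\beta$, which satisfies \eqref{mono}. Since $\Gamma''=W\ge0$, the function $\Gamma$ is convex, and so $\Gamma'(T)/(2T)\to\beta$. This is \eqref{defbeta}.
\end{proof}

\section{Ground States and Capture}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $f_0^n\to f_0$ in $\X_A$. By Proposition \ref{cauchy}, $\Gamma^n(T)\to\Gamma(T)$ for each $T$. Since the constant in \eqref{mono} is uniform,
\[
\liminf_{n\to\infty}\beta(f_0^n)\ge T^{-2}\Gamma(T)-C_AT^{-2/3}\ln^2(T).
\]
Letting $T\to\infty$ proves lower semicontinuity, so $\Ga$ is open. The set $\Sc$ is open by Proposition \ref{criteria}. For a scattering solution,
\[
W=-\int x\cdot E\rho\,dx\le\norm{E}\int|x|\rho\,dx\lesssim t^{-1},
\]
so $\beta=0$. Hence $\Sc\cap\Ga=\emptyset$.

(ii) Since $I\ge0$, \eqref{virial} gives $\beta\ge-\En$. If $f_0\ne0$, the energy of $\lambda f_0$ is negative for large $\lambda$, and then $\lambda f_0\in\Ga$. Also $0\in\Sc$. A segment cannot be covered by two disjoint open sets which both meet it, so some $\lambda f_0$ lies in $\Ma$.

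Let $f_0\in\Ma$. Then $\beta=0$, and \eqref{mono} gives
\[
\int_0^TW\,dt\le T^{-1}\Gamma(2T)\lesssim T^{1/3}\ln^2(T).
\]
The pseudo-conformal identity reads
\[
\frac12\iint|x-tv|^2f\,dx\,dv=I(0)+t^2W(t)-\int_0^tsW(s)\,ds .
\]
By the usual interpolation with $\norm{f}$,
\[
\norm{\rho}_{L^{5/3}}^{5/3}\lesssim t^{-2}\iint|x-tv|^2f\lesssim W+t^{-2}.
\]
This proves \eqref{evap}. The three bounds in \eqref{slow} express the failure of conditions (c), (d) and (b) of Proposition \ref{criteria}. For the last one, note that $p_1-x$ is bounded uniformly in $z$.

(iii) By (ii), $\N_*<\infty$. A minimizing sequence lies in some $\X_A$, so a subsequence converges to some $f_*$. As $\Sc$ is open, $f_*\notin\Sc$. By lower semicontinuity, $\N(f_*)=\N_*$. Since $0\in\Sc$, we have $f_*\ne0$, and hence $\N_*>0$.

Let $f_*$ be any minimizer. For $0<\lambda<1$ we have $\N(\lambda f_*)<\N_*$, so $\lambda f_*\in\Sc$. Thus $f_*$ is a limit of points outside the open set $\Ga$, and $f_*\in\Ma$. As no element of $\Ga$ scatters or is a minimizer, $\N>\N_*$ on $\Ga$.

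Finally, every nonzero stationary solution has $\beta=W/2>0$. Suppose that such solutions $F_n$ satisfy $\N(F_n)\to\N_*$. By the argument above, a subsequence converges to a minimizer $F\ne0$. By Proposition \ref{cauchy}, $F$ is stationary. Then $F\in\Ga$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{capture}]
The function $F(x,-v)$ satisfies the same hypotheses as $F$. Reversing time, it is therefore enough to construct a solution which equals $F$ plus radiation for all sufficiently negative times and which scatters as $t\to+\infty$. We send a fast shell through $F$. The impulse it delivers focuses $F$ so strongly that Corollary \ref{small} applies.

\emph{Step 1: the data.} Choose a smooth function $h_0=\chi(|y|)\psi(|w|)\ge0$ supported in $\{|y|\le1,\ 1\le|w|\le2\}$, with $\chi(0)>0$ and $\psi\not\equiv0$. Let $e(\sigma,y)$ be the field generated by the free solution $h_0(y-\sigma w,w)$. The field $k(y)=\int_{-4}^4e(\sigma,y)\,d\sigma$ is smooth and radial, with negative divergence at the origin. Hence
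\[
k(y)=-c\,y+O(|y|^3),\qquad c>0 .
\]
We first take $\kappa$ large and set $R=\kappa^{1/2}$. We then take $U$ large depending on $\kappa$, and set $\eps=\kappa R/(cU)$.

We use the units \eqref{scaling}. At time $\sigma=-4$ we prescribe the sum of a \emph{core}, equal to $F$ in the original units, and a \emph{shell} $\eps h_0(y+4w,w)$. Both parts are transported by the flow of the resulting spherically symmetric solution.

\emph{Step 2: the passage, $|\sigma|\le4$.} In this step $\kappa$ is fixed and $U\to\infty$. Suppose that $|w|\le3$ on the shell and that the original velocities $v$ of the core are bounded independently of $U$. By \eqref{pot}, in the new units the field of the shell is $O(\eps)$ and that of the core is $O(U^{-2})=O(\eps^2)$. So $w$ changes by $O(\eps)$, and $v$ changes by $O(U\eps)=O(\kappa R)$. For large $U$ the constant here does not depend on the bound assumed for the core. By continuity both assumptions hold throughout the passage.

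The characteristics of the shell thus stay within $O(\eps)$ of the free ones. By \eqref{stab}, its field is $\eps e+o(\eps)$ uniformly. The passage lasts $8R/U$ in the original time. A particle of the core starting at $(x,v)$ therefore ends at position $x+o(1)$, with velocity
\[
v+U\eps\,k(x/R)+o(1)=v-\kappa x+O(\kappa R^{-2})+o(1).
\]
Hence, at $\sigma=4$, the core is supported in
\begin{equation}\label{kicked}
|x|\le C_1,\qquad |v+\kappa x|\le C_1,
\end{equation}
where $C_1$ depends only on $F$ and $h_0$.

\emph{Step 3: the core alone.} Let $g$ solve \eqref{VP}, in the original units, with this core as data at time $t=-1/\kappa$. By \eqref{kicked}, initially $|x-tv|\le C_2/\kappa$ and $|v|\le C_2\kappa$ on its support. As long as these bounds hold with $2C_2$ in place of $C_2$, the density of $g$ is $\lesssim\min\{(\kappa|t|)^{-3},\kappa^3\}$. By \eqref{pot}, its field $E_g$ satisfies
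\[
\norm{E_g(t)}\lesssim\min\{(\kappa t)^{-2},\kappa^2\}.
\]
On $[-1/\kappa,0]$ this gives
\[
\int\norm{E_g}\,dt\lesssim1,\qquad \int|t|\,\norm{E_g}\,dt\lesssim\kappa^{-2}\ln\kappa .
\]
For large $\kappa$ the bounds therefore persist up to $t=0$. At that time $g\le\norm{F}$ is supported in $\{|x|\le2C_2/\kappa,\ |v|\le2C_2\kappa\}$, and $(2C_2/\kappa)^2(2C_2\kappa)\norm{F}\lesssim1/\kappa$. By Corollary \ref{small}, $g$ scatters and its velocities remain $O(\kappa)$.

\emph{Step 4: separation, $|\sigma|\ge4$.} Suppose that the core lies inside the sphere $|y|=|\sigma|/2$ and the shell lies outside it, as is the case at $\sigma=\pm4$. By Newton's theorem the shell exerts no force on the core. By uniqueness, the core is then $F$ for $\sigma\le-4$ and a time translate of $g$ for $\sigma\ge4$. Its velocities $w$ are $O(\kappa/U)$, so it stays strictly inside the sphere.

The total mass is $O(\eps)$ in the new units, so the acceleration of the shell is $O(\eps\sigma^{-2})$. Thus $|w|\ge1-O(\eps)$ on the shell, and
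\[
|y|\ge|\sigma|-1-O(\eps|\sigma|)\ge\tfrac35|\sigma| .
\]
By continuity the separation holds for all $|\sigma|\ge4$. Using Newton's theorem once more, the field of the shell is $O(\sigma^{-2})$ everywhere.

As $t\to+\infty$ the total field is therefore $O(t^{-2})$, and the solution scatters by Lemma \ref{sharp}. As $t\to-\infty$ the solution is $F$ plus the shell. After reversing and translating time, the shell $h$ is supported where $|q|$ and $|v|$ are bounded below. There the core contributes exactly $M_FK(q)$ to $\F$. We modify this field near the origin to obtain a gradient field $\F_{\rm ext}\in C^1_b$, and apply Lemma \ref{sharp} to $h$.
\end{proof}

\end{document}
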